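# The local ε-conjecture of Kato and Fukaya–Kato, and Chinburg's second conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kato's local ε-conjecture at $\ell=p$, in every rank and for every prime $p$, together with its non-commutative refinement by Fukaya and Kato. Consequences include the equivariant ε-constant conjectures of Bley–Burns and Breuning, Chinburg's $\Omega(2)$-conjecture, and the equivalence of the equivariant leading term conjectures for Artin $L$-functions at $s=0$ and $s=1$.

## 1. Introduction

Tran [Tr], following Bienenfeld and Lichtenbaum, expresses the leading term at $s=0$ of the $L$-function of a Galois lattice as a Weil-étale Euler characteristic. For tori he obtains a formula parallel to Ono's formula at $s=1$. The equivariant Tamagawa number conjecture predicts such formulas for all motives and all coefficient rings.

It has not been known that these predictions are consistent with the functional equation, even for Artin $L$-functions at $s=0,1$ once the Galois action is included. The missing local statement is the ε-conjecture at $\ell=p$, which we prove here.

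### Results

Fix a prime $p$ and a basis $\zeta$ of $\mathbb Z_p(1)$, and put $\breve{\mathbb Z}_p=W(\bar{\mathbb F}_p)$. The letter $L$ denotes a finite extension of $\mathbb Q_p$ in $\mathbb C_p$, enlarged when convenient. Reciprocity maps send uniformizers to geometric Frobenius elements.

Let $R$ be a commutative complete noetherian semilocal ring with finite residue fields of characteristic $p$. For an $R$-representation $T$ of $G_{\mathbb Q_p}$, projective of rank $d$, define graded lines
$$\mathcal L(T)=\det T\otimes_R\{w\in\breve{\mathbb Z}_p\hat\otimes R:\varphi w=\det T(\mathrm{rec}\,p)\,w\},\qquad \Delta_R(T)=\mathrm{Det}\,R\Gamma(\mathbb Q_p,T)\otimes\mathcal L(T),$$
with $\mathcal L(T)$ in degree $d$.

For a de Rham $L$-representation $V$, the Bloch–Kato exponential maps, the Hodge–Tate weights and the Deligne–Langlands constant define a trivialization $\varepsilon^{\rm dR}(V)$ of $\Delta_L(V)$. We use Nakamura's normalization [N1, §3.3]. It includes the monodromy term needed for multiplicativity, and agrees with [K2, FK] for potentially crystalline $V$ [N1, Remark 3.6].

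**Theorem A** (Kato's conjecture). *There is a unique system of trivializations $\varepsilon_R(T)$ of $\Delta_R(T)$ that commutes with base change and gives $\varepsilon^{\rm dR}(T[1/p])$ whenever $R=\mathcal O_L$ and $T[1/p]$ is de Rham. It is multiplicative in exact sequences and compatible with change of $\zeta$ and with Tate duality.*

In particular, $\varepsilon^{\rm dR}(V)$ generates the lattice $\Delta_{\mathcal O_L}(T)$. This is the local Tamagawa number conjecture $C_{EP}$ of Fontaine and Perrin-Riou, for every de Rham representation.

**Theorem B** (the Fukaya–Kato conjecture). *Let $\Lambda$ range over finite rings of $p$-power order, the rings $\mathcal O_L$, and the group rings $\mathbb Z_p[G]$ of finite groups. Put $\breve\Lambda=\breve{\mathbb Z}_p\otimes\Lambda$. There is a unique system of trivializations of*
$$\breve\Lambda\otimes_\Lambda\big(\mathrm{Det}_\Lambda R\Gamma(\mathbb Q_p,T)\cdot\mathrm{Det}_\Lambda T\big),$$
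*for all finite projective $\Lambda$-representations $T$, that commutes with base change along bimodules and gives $\varepsilon^{\rm dR}$ on de Rham representations. It satisfies the other conditions of [FK, Conjecture 3.4.3], concerning exact sequences, change of $\zeta$, Frobenius and duality.*

For a general adic ring this gives a compatible system over its finite quotients.

**Corollary C.** *Breuning's local ε-constant conjecture holds for every finite Galois extension of $p$-adic fields. For every finite Galois extension $N/F$ of number fields:*

1. *the global ε-constant conjecture of Bley and Burns holds;*
2. *Chinburg's conjecture $\Omega(N/F,2)=W_{N/F}$ [Ch] holds;*
3. *the equivariant leading term conjectures at $s=0$ and $s=1$ of [BrB] are equivalent.*

### Previous results

The case $\ell\ne p$ is due to Yasuda [Ya] and, non-commutatively, Kakde. For $\ell=p$ the known cases were:

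- rank one (Kato [K2], Venjakob [Ve]);
- abelian deformations of crystalline representations (Benois–Berger [BB], Loeffler–Venjakob–Zerbes [LVZ]);
- trianguline families, without integrality (Nakamura [N1]);
- rank two, using the $p$-adic Langlands correspondence (Nakamura [N2], Rodrigues Jacinto [RJ]).

Flach, Krause and Morin [FKM] proved $C_{EP}$ for $\mathbb Q_p(n)$ over all $p$-adic fields. Ishida and Nakamura [IN] reduced the case of cyclotomic deformations to Hodge–Tate weights zero.

The statements of Corollary C were known for tame extensions (Taylor [Tay], [BlB, Br]) and absolutely abelian extensions [BlB, Br, BF]. They were also known for special wild families, such as certain weakly ramified extensions [BC1] and extensions of small degree [BD]. See [Ni] for a survey.

### Method

The vectors $(1+X)\varphi^n(e_i)$ trivialize the determinant of Iwasawa cohomology near the boundary of weight space. Birkhoff factorization moves this trivialization to the centre, and the result converges as $n\to\infty$ (§3).

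The ratio of this limit to $\varepsilon^{\rm dR}$ depends only on the Weil representation (§4). For induced characters the ratio is constant, by analytic continuation along a Lubin–Tate character variety (§5). Brauer induction then shows that it is $1$ (§6). Group rings are treated in §7.

Several ingredients have precedents. The bases of $D^{\psi=0}$ go back to [CC, Co, KPX]. Nakamura [N2] proposed defining ε through $\det D^{\psi=0}$, using Colmez's convolution. Proposition 4.1 is modelled on Perrin-Riou's $\delta(V)$ and on [IN]. The twisting argument in §6 is Deligne's. Working first over a localized Iwasawa algebra follows Burns, Kato and Ritter–Weiss; compare [Ni].

## 2. Notation and quoted results

We use cyclotomic $(\varphi,\Gamma)$-modules in the variable $X$, with $t=\log(1+X)$ and $\Gamma=\{\sigma_a:a\in\mathbb Z_p^\times\}$. The cyclotomic character has weight $1$. Let $\nu=1$ for odd $p$ and $\nu=2$ for $p=2$. For $n\ge\nu$ put
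$$\gamma_n=\sigma_{\exp(p^n)},\quad\Gamma_n=\gamma_n^{\mathbb Z_p},\quad Y_n=\gamma_n-1,\quad Y=Y_\nu,\quad\nabla=p^{-n}\log\gamma_n .$$
The characters of $\Gamma/\Gamma_{\rm tor}$ form an open unit disc $\mathcal U$ with coordinate $Y$.

Let $D$ have rank $d$ and determinant character $\delta=\delta_D$ of $\mathbb Q_p^\times$. Let $\mathcal L(D)$ be the line of $x\in\det D$ with $\varphi x=\delta(p)x$ and $\sigma_ax=\delta(a)x$, placed in degree $d$. For $D=D(T)$ this is $\mathcal L(T)$.

Put $\mathcal H(D)=\mathrm{Det}(R\Gamma(D)[1])$. Trivializations of $\Delta(D)$ correspond to isomorphisms $\mathcal L(D)\to\mathcal H(D)$, compatibly with exact sequences. We write $E_D^{\rm dR}$ for the isomorphism corresponding to $\varepsilon^{\rm dR}(D)$.

**(F1) Iwasawa cohomology** ([CC]; [KPX, §§3.3, 4.4]). It is computed by $C_\psi(D)=[D\xrightarrow{\psi-1}D]$ in degrees $1,2$. This complex is perfect over the Iwasawa algebra, or over weight space in the Robba setting, and commutes with base change. Its fibres are the cohomology complexes of the twists of $D$, of Euler characteristic $-d$. The module $D/(\psi-1)$ is finite over the coefficient ring.

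For an $\mathcal O_L$-representation $T$, the module $D(T)$ and the elements of $D(T)^{\psi=1}$ are overconvergent. This identifies the integral theory with the Robba theory after extension of scalars.

Let $\mathcal H^{\rm Iw}(D)$ be the base change of $\mathrm{Det}(C_\psi(D)[1])$ along $\Gamma\to\Gamma/\Gamma_{\rm tor}$. Its fibre at $Y=0$ is $\mathcal H(D)$.

**(F2) De Rham modules** [Be]. De Rham $(\varphi,\Gamma)$-modules over the Robba ring $\mathcal R_L$ are equivalent to filtered $(\varphi,N,G_{\mathbb Q_p})$-modules. Subobjects of the Weil–Deligne representation $W(D)$ correspond to saturated submodules of $D$. For a Weil representation $W$, let $D_0(W)$ be the module with Weil–Deligne representation $W$ and all weights $0$.

Call $W$ *purely ramified* if $N=0$ and $W$ has no nonzero inertia-fixed vector.

**(F3) The de Rham isomorphism** ([N1, §3.3]; [IN, §3.1]). $E^{\rm dR}$ is multiplicative in exact sequences [N1, Lemma 3.7]. If $W(D)$ is purely ramified, then $H^0(D)=H^2(D)=0$ and
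$$0\to D_{\rm dR}/\mathrm{Fil}^0\xrightarrow{\exp}H^1(D)\xrightarrow{\exp^*}\mathrm{Fil}^0D_{\rm dR}\to0$$
is exact. Let $\theta:\det D_{\rm dR}\to\det H^1(D)$ be the induced isomorphism, and let $h_1,\dots,h_d$ be the weights. Then
$$E_D^{\rm dR}(x)=\pm\prod_i\Gamma^*(h_i)\cdot\theta\big(\varepsilon(W(D))^{-1}t^{-\sum h_i}x\big),\tag{2.1}$$
with a sign depending only on the weights. Here $\Gamma^*(h)=(h-1)!$ for $h\ge1$, and $\Gamma^*(h)=(-1)^h/(-h)!$ for $h\le0$.

**(F4) Rank one** [N1, Theorem 1.3 and §4.1]. For $D=\mathcal R_Le_\delta$, Nakamura constructs a trivialization of $\mathcal H^{\rm Iw}(D)$ over $\mathcal U$. If $D$ is de Rham, its value at $Y=0$ is $E^{\rm dR}_D(e_\delta)$. By construction, outside finitely many points it equals
$$\kappa\,(1-\varphi)^{-1}\big((1+X)^{-1}e_\delta\big).$$
Here $\kappa\in\mathbb Z_p^\times$ is a universal constant that depends only on conventions.

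## 3. Construction of the ε-isomorphism

We treat two settings together.

- **(I)** $A$ is a finite local ring of $p$-power order and $D=D(T)$, free over $A((X))$. We also allow extension of scalars to $\breve A=\breve{\mathbb Z}_p\otimes A$, with $\varphi$ and $\Gamma$ acting $\breve A$-linearly.
- **(II)** $D$ is a module over $\mathcal R_L$ and $A=L$. More generally, $D$ may be the family of unramified twists of such a module over a closed annulus $\mathrm{Sp}\,A\subset\mathbb G_m$.

In (II), fix $\rho\in p^{\mathbb Q}$ close to $1$. Put $I=[\rho,\rho^{1/p}]$ and $I_n=I^{1/p^n}$, and write $D_J$ for the sections over $|X|\in J$.

A basis $e=(e_1,\dots,e_d)$ of $D$ is *normalized* if $\wedge e=e_1\wedge\dots\wedge e_d$ generates $\mathcal L(D)$. Put $j_n(x)=(1+X)\varphi^n(x)$.

### 3.1. Bases near the boundary

Let $B$ be one of the following Banach rings:

- $A((X))$, with an $X$-adic norm (here $A$ need not be commutative);
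- the ring of functions on a closed annulus over $\mathrm{Sp}\,A$;
- $\mathcal O^\dagger_\rho=\{\sum a_iX^i:a_i\in\mathcal O_L,\ |a_i|\rho^i\to0\text{ as }i\to-\infty\}$, with the $\rho$-Gauss norm.

Let $D_B$ be the corresponding module, normed by a basis $e$. Write $B(Y_n)$ for $B$ with $X$ renamed $Y_n$. The symbol $o(1)$ denotes elements of $B$ tending to $0$ as $n\to\infty$.

**Lemma 3.1.** *For large $n$, the action of $Y_n$ on $j_n(D_B)$ extends uniquely by continuity to $B(Y_n)$, and $j_n(e)$ is a basis. For fixed $x=\sum x_ie_i$, the coordinates of $j_n(x)$ are $(x_i+o(1))(Y_n)$.*

*Proof.* We have $Y_nj_n=j_nS_n$, where
$$S_n=(1+X)^{(\exp(p^n)-1)/p^n}\gamma_n-1 .$$
Since $\gamma_n(X)/X\to1$ and $\gamma_ne_i\to e_i$, the operators $\gamma_n$ tend to $1$ in operator norm. Hence $\eta_n=\|S_n-X\|\,|X^{-1}|$ tends to $0$.

When $\eta_n<1$, the operator $S_n$ is invertible and $\|S_n^i-X^i\|\le\eta_n|X^i|$ for all $i\in\mathbb Z$. So $f(S_n)$ is defined for $f\in B$, and $\|f(S_n)-f(X)\|\le\eta_n|f|$.

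The map $(f_i)\mapsto\sum f_i(S_n)e_i$ is therefore within $\eta_n$ of the isometry $(f_i)\mapsto\sum f_ie_i$. It is thus bijective, and its inverse is within $\eta_n$ of the inverse isometry. ∎

By continuity, these module structures are compatible with changes of $n$, of radius and of coefficients, and with morphisms of modules.

In (I) we have $D^{\psi=0}=\bigoplus_{\sigma\in\Gamma/\Gamma_n}\sigma j_n(D)$. In (II) we have $D_{I_n}^{\psi=0}=\bigoplus_\sigma\sigma j_n(D_I)$. Let $M_n$ be the module of $\Gamma_{\rm tor}$-coinvariants. It is free with basis $j_n(e)$, over $A((Y))$ in (I) and over $\mathcal O(\mathrm{Sp}\,A\times C_n)$ in (II). Here $C_n\subset\mathcal U$ is the annulus $|Y_n|\in I$. Consecutive annuli $C_n$ meet in a circle, and they tend to the boundary of $\mathcal U$.

The next lemma is known pointwise [Co, KPX]. We include a proof because we need uniformity over $\mathrm{Sp}\,A$.

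**Lemma 3.2.** *Over $A((Y))$, respectively over $\mathrm{Sp}\,A\times C_n$ for large $n$, the complex $C_\psi(D)$ is a projective module in degree $1$. The map $1-\varphi:D^{\psi=1}\to D^{\psi=0}$ identifies this module with $M_n$.*

*Proof.* (I) The modules $D^{\varphi=1}$ and $D/(\psi-1)$ are finite, so a power of $Y$ kills them. If $y\in D^{\psi=0}$, then $Y^ky\to0$. For large $k$ the series $z=\sum_{i\ge0}\varphi^i(Y^ky)$ therefore converges, and it satisfies $\psi z=z$ and $(1-\varphi)z=Y^ky$. Hence $D^{\psi=1}[1/Y]\cong D^{\psi=0}$.

(II) We take $\Gamma_{\rm tor}$-invariants throughout. Fix $n_0$ beyond which Lemma 3.1 holds, and put $J=I_{n_0}\cup I_{n_0+1}$.

For large $n$ and every $y\in C_n$, the operator $P=Y-y$ is invertible on $D_J$ and on $D_{I_{n_0+1}}$. Indeed, some fixed $Y_m$ has norm at most $1/2$ on these spaces, whereas $|Y_m(y)|>1/2$. For large $n$ it is also invertible on the finite $A$-module $D/(\psi-1)$. These facts pass to the fibres over $\mathrm{Sp}\,A$, and it suffices to prove the lemma on each fibre.

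Since $\psi$ improves the radius of convergence, $D^{\psi=1}$ embeds in $D_J$. So the fibre of $C_\psi(D)$ at $y$ is $D^{\psi=1}/P$ in degree $1$, and it has dimension $d$. It remains to show that it injects into $M_n/P$.

Suppose $z\in D^{\psi=1}$ and $(1-\varphi)z\in PM_n$. The modules $M_m$, $m\ge n_0$, glue to a vector bundle. Hence $(1-\varphi)z=Pw$ with $w\in D^{\psi=0}$ defined on $\bigcup_{m\geq n_0}I_m$. Put $z'=P^{-1}z\in D_J$. Then $z'=w+\varphi z'$ on $I_{n_0+1}$, and this equation continues $z'$ to every $I_m$. We obtain $z'\in D^{\psi=1}$ with $Pz'=z$. ∎

Thus $\beta_n(e)=j_n(e_1)\wedge\dots\wedge j_n(e_d)$ generates $\mathcal H^{\rm Iw}(D)$ over $A((Y))$, respectively over $\mathrm{Sp}\,A\times C_n$. For a fixed matrix $Q$ over $B$, Lemma 3.1 gives
$$\beta_n(eQ)=(\det Q+o(1))(Y_n)\cdot\beta_n(e).\tag{3.1}$$

### 3.2. The limit

Every unit $f$ of $A((Y))$, or of a closed annulus over $\mathrm{Sp}\,A$, has a unique Birkhoff factorization
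$$f=\langle f\rangle\,Y^af_+f_-,\qquad \langle f\rangle\in A^\times,\ a\in\mathbb Z .$$
In (II), $f_+$ is a unit on the disc about $0$ with $f_+(0)=1$, and $f_-$ is a unit on the disc about $\infty$ with $f_-(\infty)=1$. In (I), $f_+\in1+YA[[Y]]$ and $f_-\in1+Y^{-1}\mathfrak m_A[Y^{-1}]$. Over $\breve A$ we work on each local factor. The factorization is obtained by removing the dominant monomial and then approximating successively.

The map $f\mapsto\langle f\rangle$ is multiplicative, functorial in $A$, and unchanged on shrinking the annulus. It equals $f(0)$ on units of the disc. If $|f-1|<1$, then $|\langle f\rangle-1|\le|f-1|$.

Let $\beta$ be a generator of $\mathcal H^{\rm Iw}(D)$ over $A((Y))$ or over an annulus. Choose a generator $s$ over $A[[Y]]$ or over the corresponding closed disc. (Line bundles on the product of an annulus and a disc are trivial [vdP].) Write $\beta=fs$ and put
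$$\langle\beta\rangle=\langle f\rangle\,s(0)\in\mathcal H(D).$$
This generator does not depend on $s$.

**Proposition 3.3.** *For a normalized basis $e$, the formula*
$$E_D(\wedge e)=\kappa^d\,\delta(-1)\lim_{n\to\infty}\delta(p)^{-n}\langle\beta_n(e)\rangle\tag{3.2}$$
*defines an isomorphism $E_D:\mathcal L(D)\to\mathcal H(D)$, independent of $e$ and $\rho$. In (I) the sequence is eventually constant. The isomorphisms $E_D$ commute with base change and are multiplicative in exact sequences. If $D$ is de Rham of rank one, then $E_D=E_D^{\rm dR}$.*

*Proof.* We have $j_{n+1}(e)=j_n(\varphi e)$, and the matrix of $\varphi$ has determinant $\delta(p)$. Apply (3.1), using the circle $|X|=\rho^{1/p}$ in (II). This gives
$$\beta_{n+1}(e)=\delta(p)\,(1+o(1))(Y_n)\,\beta_n(e).\tag{3.3}$$
So the sequence converges to a generator. In (I) the error factor eventually lies in $1+YA[[Y]]$.

Formula (3.1) also gives independence of $e$. Independence of $\rho$ follows by applying Lemma 3.1 to an interval containing both choices. Base change is clear. For an exact sequence, use a normalized basis of the submodule followed by a lift of a normalized basis of the quotient.

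In rank one, $\delta(p)^{-n}\beta_n(e_\delta)=(1+X)e_\delta$. Also $(1+X)^{-1}e_\delta=\delta(-1)\sigma_{-1}((1+X)e_\delta)$. By (F4), $\kappa\delta(-1)\delta(p)^{-n}\beta_n(e_\delta)$ therefore extends to a generator over $\mathcal U$, with value $E_D^{\rm dR}(e_\delta)$ at $0$. ∎

For $R$ as in Theorem A, define $E_T$, and hence $\varepsilon_R(T)$, as the limit over the finite quotients of $R$.

**Proposition 3.4.** *For an $\mathcal O_L$-representation $T$ we have $E_T\otimes L=E_{D_{\rm rig}(T[1/p])}$.*

*Proof.* Choose a normalized basis $e$ over $\mathcal O^\dagger_\rho$ and a generator $s$ of $\mathcal H^{\rm Iw}(T)$ over $\mathcal O_L[[Y]]$. Let $\mathcal O_n$ be the ring $\mathcal O^\dagger_{\rho_n}$ in the variable $Y$, where $\rho_n=\rho^{1/p^{n-\nu}}$. These rings increase with $n$. An element of one of them that is nonzero modulo $\mathfrak m_L$ becomes a unit in $\mathcal O_n$ for large $n$.

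By Lemma 3.2 modulo $\mathfrak m_L$, Iwasawa cohomology becomes a free module in degree $1$ after inverting a distinguished polynomial. By (F1) and Lemma 3.1 there is therefore an $n_0$ such that, for $n\ge n_0$, the map $1-\varphi$ sends $s$ to $g_n\beta_n(e)$ with $g_n\in\mathcal O_n$. The same $g_n$ serves modulo each $p^r$ and on the circle $|Y|=\rho_n$. In particular $g_n\ne0$ modulo $\mathfrak m_L$.

Increase $n_0$ if necessary. Formula (3.3) over $\mathcal O^\dagger_{\rho^{1/p}}$ then gives $g_{n+1}/g_n\in\mathcal O_{n+1}^\times$ for $n\ge n_0$. Since $g_{n_0}$ eventually becomes a unit, $g_n\in\mathcal O_n^\times$ for large $n$.

Such a unit has the form $cY^a(1+h)$ with $c\in\mathcal O_L^\times$, $h\in\mathcal O_n$ and $|h|<1$. Its Birkhoff factorization on the circle therefore takes place in $\mathcal O_n$, and reduces to its factorization modulo each $p^r$. So the two limits (3.2) agree. ∎

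## 4. Reduction to Weil representations

For a de Rham module $D$ over $\mathcal R_L$, define $c(D)\in L^\times$ by
$$E_D^{\rm dR}=c(D)\,E_D .$$
The function $c$ is multiplicative in exact sequences and equals $1$ in rank one. We must show that $c=1$. For purely ramified $W$, put $c(W)=c(D_0(W))$.

**Proposition 4.1.** *If $W(D)$ is purely ramified, then $c(D)=c(W(D))$.*

*Proof.* Choose a basis $v_1,\dots,v_d$ of $D_{\rm dR}(D)$ such that the $t^{h_i}v_i$ span $D^+_{\rm dif}(D)$. Let $D'\subset D$ be obtained by replacing $h=h_1$ by $h+1$. A chain of such modifications joins $D$ to $D_0(W(D))$, so it suffices to prove $c(D')=c(D)$. Note that $\mathcal L(D')=t\mathcal L(D)$ and $\delta_{D'}(a)=a\,\delta_D(a)$.

Localization at the points $\zeta_{p^m}-1$ identifies $D/D'$ with the germs, as $m\to\infty$, of sequences in $\prod_m(L\otimes\mathbb Q_p(\zeta_{p^m}))t^hv_1$. The operator $\psi$ acts through $p^{-1}\mathrm{Tr}$. Thus $\psi-1$ is surjective on $D/D'$. By the normal basis theorem, its kernel is the structure sheaf of the reduced divisor $\nabla=h$.

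The map $\iota:\mathcal H^{\rm Iw}(D')\to\mathcal H^{\rm Iw}(D)$ induced by inclusion therefore has exactly this divisor. So
$$\mu=\iota/(\nabla-h)$$
is an isomorphism over $\mathcal U$. We compare both $E$ and $E^{\rm dR}$ under $\mu$.

*The isomorphisms $E$.* Choose normalized bases with $\wedge e'=t\,(\wedge e)$, and work on a circle where $t$ has no zero. By (3.1), $\iota\beta_n(e')=(t+o(1))(Y_n)\beta_n(e)$. Also $p^n(\nabla-h)=t(Y_n)-p^nh$. Hence
$$\mu\big(\delta_{D'}(p)^{-n}\beta_n(e')\big)=(1+o(1))(Y_n)\,\delta_D(p)^{-n}\beta_n(e).$$
It follows that $\mu E_{D'}(tx)=-E_D(x)$.

*The isomorphisms $E^{\rm dR}$.* We claim that $\mu E^{\rm dR}_{D'}(tx)=\pm E_D^{\rm dR}(x)$, with a sign depending only on $(h_1,\dots,h_d)$.

Suppose $h\neq0$. Then $H^1(D')\to H^1(D)$ is an isomorphism compatible with $\exp$ and $\exp^*$, and $\mathrm{Fil}^0$ is unchanged. At $Y=0$ we have $\mu=\iota/(-h)$. The claim follows from (2.1) and $\Gamma^*(h+1)=h\Gamma^*(h)$.

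Suppose $h=0$, so that the $\Gamma^*$-factors agree. Near $Y=0$ both Iwasawa complexes are vector bundles in degree $1$. For $i\ge2$ choose local sections $z_i$ for $D'$ such that $z_i(0)=\exp(v_i)$ if $h_i>0$, and $\exp^*z_i(0)=v_i$ if $h_i\le0$. Choose a local section $z_1$ for $D$ with $\exp^*z_1(0)=v_1$.

The operator $\nabla$ maps $D$ into $D'$. By [IN, Theorem 2.2.5(3)], the induced map $H^1(D)\to H^1(D')$ is $\exp_{D'}\circ\exp_D^*$. So $\nabla z_1$ is a section for $D'$ with value $\exp_{D'}(v_1)$. The claim now follows from
$$\mu(\nabla z_1\wedge z_2\wedge\dots\wedge z_d)=z_1\wedge\dots\wedge z_d .$$

We have shown that $c(D')/c(D)$ depends only on the weights. To evaluate it, take $D$ to be a direct sum of ramified rank one modules with those weights. Then $c(D)=c(D')=1$. ∎

**Proposition 4.2.** *For purely ramified $W$ there is an integer $m$ such that $c(W\otimes\mathrm{unr}(u))=c(W)u^m$ for all $u\in\bar{\mathbb Q}_p^\times$.*

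*Proof.* Consider the unramified twists of $D_0(W)$ over a closed annulus in $\mathbb G_m$. By Proposition 3.3, $E$ is analytic in $u$.

So is $E^{\rm dR}$, by (2.1). Indeed, the groups $H^1$ form a vector bundle. The map $\exp^*$ is induced by localization at one fixed point $\zeta_{p^r}-1$ [IN, Theorem 2.2.4], so it is analytic. The constant $\varepsilon(W\otimes\mathrm{unr}(u))$ is a monomial in $u$.

Thus $c$ is an invertible analytic function on $\mathbb G_m$, and every such function is a monomial. ∎

## 5. Induced characters

Let $K/\mathbb Q_p$ be finite. For a ramified smooth character $\chi$ of $K^\times$, the representation $\mathrm{Ind}_K^{\mathbb Q_p}\chi$ is purely ramified. Put $c_K(\chi)=c(\mathrm{Ind}\,\chi)$.

**Theorem 5.1.** *The value $c_K(\chi)$ is independent of the ramified character $\chi$.*

### 5.1. Lubin–Tate theory

Let $\pi$ be a uniformizer, $q$ the residue cardinality, and $b$ a generator of the inverse different. Put $b_n=b\pi^{-n}$ and $b^*=b\pi^{-\mathrm{ord}\,b}$. Let $\mathbf e$ be the additive character of $K$ obtained from $\zeta$ and the trace. For a character $\eta$ of $\mathcal O_K^\times$ of conductor $\pi^n$, $n\geq1$, put
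$$\tau(\eta)=\sum_{a\in(\mathcal O_K/\pi^n)^\times}\eta(a)\mathbf e(ab_n).$$
Then $\tau(\eta)\tau(\eta^{-1})=\eta(-1)q^n$.

Let $\mathcal F$ be a Lubin–Tate group for $\pi$, with division fields $K_n$, character $\chi_{\rm LT}$, and invariant derivation $\partial=d/d\log_{\mathcal F}$. Let $\omega=(\omega_n)$ generate its Tate module, and let $t_{\mathcal F}\in B_{\rm dR}$ be the period of $\omega$. We use three known facts.

**(L1) Periods.** Let $\Psi(Z)=\exp(\Omega\log_{\mathcal F}Z)$ be the homomorphism $\mathcal F\to\hat{\mathbb G}_m$ over $\mathcal O_{\mathbb C_p}$ inducing $a\omega\mapsto\mathrm{Tr}(ab)\zeta$. Then $\Psi([a]\omega_n)=\mathbf e(ab_n)$ and
$$t_{\mathcal F}/t\equiv b/\Omega\pmod{\mathrm{Fil}^1B_{\rm dR}}.$$
The congruence is the compatibility of the Hodge–Tate decomposition with Cartier duality ([Ta]; [Fo, §5]). Explicitly, the identity component of $\omega$ in $T\mathcal F\otimes_{\mathbb Z_p}\mathbb C_p$ is $t_{\mathcal F}\partial\in\mathrm{Lie}\,\mathcal F\otimes\mathbb C_p(1)$. The map $\Psi$ sends this component to $b\zeta$ and acts by $\Omega$ on Lie algebras.

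**(L2) Fourier theory** [ST]. Over $\mathbb C_p$, the locally $K$-analytic characters of $\mathcal O_K$ form an open disc. Every analytic function on the open unit disc has the form $Z\mapsto\int_{\mathcal O_K}\Psi([y]Z)\,d\lambda(y)$ for a locally $K$-analytic distribution $\lambda$.

**(L3) Kato's explicit reciprocity law** ([K1, II, Theorem 2.1.7]; see also [SV]). Let $\mathbf u=(u_n)$ be a norm-compatible system of units, with Coleman series $g$. For $k,n\ge1$, twist its Kummer class by $\omega^{\otimes-k}$ and project to level $K_n$. The dual exponential of the resulting class is
$$\pm\frac{\pi^{-nk}}{(k-1)!}\,(\partial^k\log g)(\omega_n)\cdot t_{\mathcal F}^k\,t^{-1}\otimes\omega^{\otimes-k}\otimes\zeta ,$$
with a fixed sign.

### 5.2. A family of representations

Let $\mathfrak Y$ be the rigid space of locally $K$-analytic characters $\xi$ of $\mathcal O_K^\times$ that are trivial on the roots of unity $\mu(K)$. The logarithm identifies $\mathcal O_K^\times/\mu(K)$ with an open subgroup of some $\pi^{-r}\mathcal O_K$. By (L2), $\mathfrak Y_{\mathbb C_p}$ is a finite étale quotient of a disc. So it is a smooth connected curve.

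Let $V_\xi=Lv$ be the character $\chi_{\rm cyc}\cdot(\xi\circ\chi_{\rm LT})^{-1}$ of $G_K$. Remove from $\mathfrak Y$ the at most two points where $H^0$ or $H^2$ is nonzero. On the remaining connected curve $\mathfrak Y^\circ$, the groups $H^1(K,V_\xi)$ form a vector bundle of rank $[K:\mathbb Q_p]$.

Call $\xi\in\mathfrak Y$ *classical* if $\xi=\eta x^k$, meaning $\xi(a)=\eta(a)a^k$, with $k\ge1$ and $\eta\ne1$ of finite order. Every such $\eta$ occurs, for all positive $k$ in one congruence class modulo $|\mu(K)|$. Extend $\eta$ to $K^\times$ by $\eta(\pi)=1$.

At a classical point, $V_\xi$ is de Rham. Its weight is $1-k$ at the identity embedding of $K$ and $1$ at every other embedding $\sigma$. Its Weil character is
$$W_\xi(y)=\eta(y)^{-1}(\pi^k/q)^{\mathrm{ord}\,y}.\tag{5.1}$$

Choose $g_\sigma\in G_{\mathbb Q_p}$ extending $\sigma$, with $g_{\rm id}=1$. The vectors $v_\sigma=g_\sigma\otimes v$ form a basis of $\mathrm{Ind}\,V_\xi$. At a classical point write $D_{\rm dR}(\mathrm{Ind}\,V_\xi)=\bigoplus_\sigma D_\sigma$. The Hodge–Tate comparison, normalized by powers of $t$, identifies $D_\sigma\otimes_L\mathbb C_p$ with $\mathbb C_pv_\sigma$. Let $y_\sigma$ correspond to $v_\sigma$.

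**Lemma 5.2.** *For $\sigma\ne\mathrm{id}$, there is an analytic section $z_\sigma$ of $H^1(K,V_\xi)$ over $\mathfrak Y^\circ_{\mathbb C_p}$ whose value at each classical point is $\exp(y_\sigma)$.*

*Proof.* Let $\mathrm{Sp}\,A\subset\mathfrak Y^\circ$ be affinoid. The Tate dual family is $Av^*$, with character $\xi\circ\chi_{\rm LT}$. On an open subgroup this character is $\exp(s\log\chi_{\rm LT})$ for some $s\in A$.

Since $\chi_{\rm LT}$ has weight $0$ at $\sigma$, we have $\log\chi_{\rm LT}(g)=(g-1)z$ for some $z\in\mathbb C_p\otimes_{K,\sigma}L$. Subtracting an algebraic approximation and shrinking the subgroup makes $z$ arbitrarily small. Then $\exp(-sz)v^*$ is a basis of $\mathcal C=\mathbb C_p\hat\otimes_{K,\sigma}Av^*$ that is invariant under this subgroup.

By Galois descent, $\mathcal C=\mathbb C_p\hat\otimes_{K,\sigma}P$, where $P=\mathcal C^{G_K}$ is an invertible $A$-module. By [Ta], cup product with $\log\chi_{\rm cyc}$ identifies $P$ with $H^1(K,\mathcal C)$. We obtain a functional
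$$H^1(K,Av^*)\to H^1(K,\mathcal C)\cong P\xrightarrow{g_\sigma\otimes1}(\mathbb C_p\hat\otimes_LA)\,v^*,$$
compatible with base change.

At a classical point, the map to $P$ is the $\sigma$-component of $\exp^*$, by Kato's description of $\exp^*$ [K1, II, §1]. The functional is therefore $a\mapsto(\exp^*a,y_\sigma)$. Up to a fixed sign, this is the Tate pairing of $a$ with $\exp(y_\sigma)$. Tate duality in families now gives $z_\sigma$. ∎

### 5.3. Proof of Theorem 5.1

Let $\mathbf u$ be a norm-compatible system of units. Its Kummer class defines an analytic section $\mathbf u_\xi$ of $H^1(K,V_\xi)$. Let $\lambda$ be the distribution attached to $\log g$ by (L2). The function $\lambda(\xi)=\int_{\mathcal O_K^\times}\xi\,d\lambda$ is analytic on $\mathfrak Y_{\mathbb C_p}$.

Let $\eta$ have conductor $\pi^n$ with $n\ge1$, and let $k\ge0$. The sum $\sum_a\eta(a)^{-1}\mathbf e(ayb_n)$ equals $\eta(y)\tau(\eta^{-1})$ for units $y$ and vanishes for other $y\in\mathcal O_K$. Hence
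$$\sum_{a\in(\mathcal O_K/\pi^n)^\times}\eta(a)^{-1}(\partial^k\log g)([a]\omega_n)=\Omega^k\,\tau(\eta^{-1})\,\lambda(\eta x^k).\tag{5.2}$$

We first choose $\mathbf u$ so that $\lambda$ is not identically zero on $\mathfrak Y$. Take $k=0$ and $\eta\neq1$ trivial on $\mu(K)$. The left side of (5.2) is then the $\eta$-resolvent of $\log u_n$. By class field theory and compactness, every element of $K_n$ with norm $1$ to $K$ occurs as some $u_n$. The logarithms of these elements span the trace-zero subspace, on which the resolvent is not identically zero. So a suitable $\mathbf u$ exists.

At a classical point write $\exp^*\mathbf u_\xi=\alpha(\xi)y_{\rm id}$. The map $\exp^*$ takes corestriction to trace. So (L3), (L1) and (5.2) give
$$\alpha(\xi)=\pm\frac{b_n^k\,\tau(\eta^{-1})}{(k-1)!}\,\lambda(\xi).$$
Tate's formula for the ε-constant of (5.1), together with inductivity in degree zero, gives
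$$\varepsilon(\mathrm{Ind}\,W_\xi)=C_1\,\pi^{-k\,\mathrm{ord}\,b_n}\,\eta(b_n)\,q^{-n}\,\tau(\eta).$$
Here and below the $C_i$ are nonzero constants independent of $\xi$. Multiplying these formulas gives
$$\Gamma^*(1-k)^{-1}\,\varepsilon(\mathrm{Ind}\,W_\xi)\,\alpha(\xi)=C_2\,\xi(-b^*)\,\lambda(\xi).\tag{5.3}$$
The right side is analytic in $\xi$.

The representations $\mathrm{Ind}\,V_\xi$ are specializations of one representation $\mathbb T$ over $R=\mathcal O_L[[\mathcal O_K^\times]]$. Choose a generator $\mathbf x=w\bigwedge_\sigma v_\sigma$ of $\mathcal L(\mathbb T)$, with $w\in(\breve{\mathbb Z}_p\hat\otimes R)^\times$. At classical points with $\lambda(\xi)\ne0$, formulas (2.1) and (5.3) give
$$E^{\rm dR}(\mathbf x)=C_3\,\frac{w(\xi)}{\xi(-b^*)\lambda(\xi)}\;\mathbf u_\xi\wedge\bigwedge_{\sigma\ne\rm id}z_\sigma(\xi).$$

On the other hand, $E_{\mathbb T}(\mathbf x)$ is a nowhere vanishing analytic section of $\det H^1$. By Proposition 3.4, it specializes to the isomorphisms used to define $c$. Taking the ratio, we obtain a meromorphic function $\Phi$ on $\mathfrak Y^\circ_{\mathbb C_p}$, analytic where $\lambda\ne0$, which equals $c(D_{\rm rig}(\mathrm{Ind}\,V_\xi))$ at these classical points.

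By (5.1) and Propositions 4.1 and 4.2, there are integers $m(\eta)$ such that
$$\Phi(\eta x^k)=c_K(\eta^{-1})\,(\pi^k/q)^{m(\eta)}.\tag{5.4}$$
(If $f$ is the residue degree of $K$, then $z\mapsto c_K(\eta^{-1}z^{\rm ord})$ becomes a monomial under $z=u^f$, so it is itself a monomial.)

Fix $\eta\ne1$. The zeros of $\lambda$ are isolated, so there is a classical point $\eta x^k$ at which $\lambda\neq0$. Put $k_j=k+(q-1)p^j$. For large $j$ the points $\eta x^{k_j}$ are classical, and they converge to $\eta x^k$. Hence $\Phi(\eta x^{k_j})$ tends to the nonzero value $\Phi(\eta x^k)$. In view of (5.4), this forces $m(\eta)=0$.

Thus $\Phi$ equals $c_K(\eta^{-1})$ on a convergent sequence of distinct points. Since the curve is connected, $\Phi$ is constant with this value. This holds for every $\eta\neq1$, with the same $\Phi$. Finally, $m(\eta)=0$ shows that unramified twists do not change the value. ∎

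## 6. The interpolation property

**Theorem 6.1.** *For every de Rham $(\varphi,\Gamma)$-module $D$ over $\mathcal R_L$, we have $E_D=E^{\rm dR}_D$.*

*Proof.* Let $c_K$ be the constant given by Theorem 5.1. We first show that $c_K=1$. Brauer induction in degree zero [De, 1.5] gives
$$\mathrm{Ind}_K^{\mathbb Q_p}1-[K:\mathbb Q_p]\cdot1=\sum_jn_j\,\mathrm{Ind}_{K_j}^{\mathbb Q_p}(\chi_j-1).$$
Twist by a finite order character $\eta$ of $\mathbb Q_p^\times$ so ramified that every character in this identity becomes ramified. Applying $c$ gives
$$c_K\,c(\eta)^{-[K:\mathbb Q_p]}=\prod_j(c_{K_j}/c_{K_j})^{n_j}=1 .$$
Since $c(\eta)=1$, we get $c_K=1$.

By (F2), multiplicativity and the rank one case, we may assume that $W(D)$ is absolutely irreducible of dimension greater than $1$. It is then purely ramified, and it is an unramified twist of a faithful representation $W_0$ of a finite Galois group $G$. By Proposition 4.1, it suffices to write $W_0$ as an integral combination of inductions of *ramified* characters.

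The inertia subgroup of $G$ is nontrivial and solvable, so it contains a nontrivial abelian normal subgroup $Z$ of $G$. By Clifford theory $W_0=\mathrm{Ind}_H^GW_1$, where $Z$ acts on $W_1$ through a character $\vartheta\ne1$.

Brauer's theorem for $H/Z$ gives $1=\sum n_i\mathrm{Ind}_{H_i}^H\lambda_i$, where $H_i/Z$ is nilpotent and $\lambda_i$ is a character trivial on $Z$. The representation $W_1|_{H_i}\otimes\lambda_i$ factors through $H_i/\ker\vartheta$. This group is nilpotent, because $Z/\ker\vartheta$ is central in it.

Each irreducible constituent is therefore induced from a character of a subgroup containing the centre. That character restricts to $\vartheta$ on $Z$, so it is ramified. ∎

Propositions 3.3 and 3.4 and Theorem 6.1 prove the existence and multiplicativity assertions of Theorem A. Uniqueness holds because universal framed deformation rings are reduced and $\mathbb Z_p$-flat, with Zariski dense crystalline points [BIP]. Change of $\zeta$ and duality are proved at the end of §7.

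## 7. Non-commutative coefficients

Let $G$ be a finite group, $\Lambda=\mathbb Z_p[G]$ and $\Lambda_N=\Lambda/p^N$. Take $L$ to be a splitting field for $G$ that is Galois over $\mathbb Q_p$. Choose a lattice $M_\chi$ in each irreducible representation $\chi$.

**Lemma 7.1.**

1. *An element $x\in K_1(\breve\Lambda)$ is determined by its determinants $\det_\chi x\in(\breve{\mathbb Z}_p\otimes\mathcal O_L)^\times$.*
2. *There is an $N_0$ such that, for $N>N_0$, every $\mathrm{Gal}(L/\mathbb Q_p)$-equivariant family $r_\chi\equiv1\bmod p^N$ equals $(\det_\chi x)$ for some $x\in1+p^{N-N_0}\breve\Lambda$.*
3. *$K_1(\breve\Lambda)=\varprojlim_N K_1(\breve\Lambda_N)$.*

*Proof.* Part 1 is the vanishing of $SK_1(\breve\Lambda)$ [IV, Corollary 2.28].

For part 2 take $x=\sum_\chi r_\chi^{1/\chi(1)}e_\chi$. Here the $e_\chi$ are the central idempotents and the roots are given by the binomial series. The denominators are bounded in terms of $|G|$.

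In part 3, injectivity follows from part 1. Given a compatible system $(x_N)$, lift each $x_N$ to $K_1(\breve\Lambda)$. The determinants of the lifts converge. By parts 1 and 2, their limit comes from a unique element of $K_1(\breve\Lambda)$, and this element maps to $x_{N-N_0}$ for every $N$. ∎

Now let $G$ be a finite quotient of $G_{\mathbb Q_p}$. Let $T_G$ be $\Lambda$, with $g$ acting by right multiplication by $g^{-1}$. By a *test module* we mean a finite free module $M$ over a finite commutative local ring $A$ of $p$-power order, with a right $G$-action. We identify $\breve{\mathbb Z}_p\otimes\mathcal L(T)$ with $\breve{\mathbb Z}_p\otimes\det T$.

**Lemma 7.2.** *Given finitely many test modules killed by $p^N$, there is an isomorphism $\mathrm{Det}\,T_G\to\mathrm{Det}(R\Gamma(T_G)[1])$ over $\breve\Lambda_N$ whose base change along each of them is $E_{M\otimes T_G}$.*

*Proof.* We first find a basis that is normalized for all $M$ at once.

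The functor $k\mapsto W_N(k)[G]^\times$ is a smooth connected affine group $\mathcal G$ over $\mathbb F_p$. Its derived group $\mathcal G'$ is connected. The group $H'=\mathrm{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p^{\rm ab})$ maps into $[G,G]\subset\mathcal G'(\mathbb F_p)$.

By the theory of the field of norms, $H'$ is the absolute Galois group of the perfect closure $\mathbf E$ of $\bar{\mathbb F}_p\cdot\mathbb F_p((X))$. This field has dimension at most $1$, so $H^1(\mathbf E,\mathcal G')=1$ by Steinberg [St, Theorem 1.9]. Hence there is an $e\in W_N(\bar{\mathbf E})[G]^\times$ that is a product of commutators and satisfies $h(e)=e\bar h$ for all $h\in H'$.

Let $\mathbf A$ be Fontaine's Cohen ring of $\mathbb F_p((X))^{\rm sep}$. We have $W_N(\bar{\mathbf E})=\bigcup_r\varphi^{-r}(\mathbf A/p^N)$. Replacing $e$ by some $\varphi^r(e)$, we may assume
$$e\in(\mathbf A\otimes T_G/p^N)^{H'}=\breve{\mathbb Z}_p\otimes D(T_G/p^N).$$
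Then $e$ is a basis of this module. If $(m_i)$ is a basis of a test module $M$, then $\bigwedge(m_i\otimes e)=\bigwedge m_i$, because $e$ is a product of commutators. So $(m_i\otimes e)$ is a normalized basis over $\breve A$.

Put $\mathcal A=\breve\Lambda_N$, with nilpotent radical $\mathfrak r$. The proofs of Lemmas 3.1 and 3.2(I) do not use commutativity. For large $n$, the vector $j_n(e)$ therefore gives an isomorphism $\beta_n$ from $\mathrm{Det}\,T_G$ to $\mathcal H^{\rm Iw}$ over $\mathcal A((Y))$.

The map $K_0(\mathcal A[[Y]])\to K_0(\mathcal A((Y)))$ is injective, so there is also an isomorphism $s$ between these objects over $\mathcal A[[Y]]$. Write $\beta_n=fs$ with $f\in K_1(\mathcal A((Y)))$.

The ring $\mathcal A((Y))$ is semilocal, so $f$ is represented by a unit. Apply the elementary divisor theorem modulo $\mathfrak r$, and then approximate successively in powers of $\mathfrak r$. This gives $f=f_+\,y\,f_-$ in $K_1$, with
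$$f_+\in\mathcal A[[Y]]^\times,\qquad y=\sum_iY^{a_i}\epsilon_i,\qquad f_-\in1+Y^{-1}\mathfrak r[Y^{-1}],$$
where the $\epsilon_i\in\mathcal A$ are orthogonal idempotents with sum $1$.

By uniqueness of the commutative factorization, $\langle\det_Mf\rangle=\det_Mf_+(0)$. So the base change of $f_+(0)s(0)$ along $M$ sends $\bigwedge m_i$ to $\langle\beta_n(m_i\otimes e)\rangle$.

The factor $\kappa^d\delta(-1)\delta(p)^{-n}$ in (3.2) is $\det_M$ of an element of $\mathbb Z_p^\times\cdot G$ that does not depend on $M$. Multiply by this element, and take $n$ so large that (3.2) has stabilized for each of the given modules. ∎

**Proposition 7.3.** *There is a unique isomorphism $E_G:\mathrm{Det}\,T_G\to\mathrm{Det}(R\Gamma(T_G)[1])$ over $\breve\Lambda$ whose base change along each $M_\chi$ is $E_{M_\chi\otimes T_G}$. Its base change along every test module $M$ is $E_{M\otimes T_G}$.*

*Proof.* Uniqueness is Lemma 7.1(1). Given $M$, choose $N>N_0$ with $p^{N-N_0}M=0$. Apply Lemma 7.2 to $M$ and the modules $M_\chi/p^N$. Lift the resulting isomorphism to $\breve\Lambda$. This is possible because reduction is injective on $K_0$ and surjective on $K_1$.

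The base changes of the lift differ from the $E_{M_\chi\otimes T_G}$ by factors $r_\chi\equiv1\bmod p^N$. These factors are Galois equivariant, because $E$ commutes with base change and is independent of the lattice by Proposition 3.4. Correct the lift by the element given by Lemma 7.1(2). The correction acts trivially on $M$. By uniqueness, the result does not depend on $M$. ∎

### Proof of Theorem B and end of the proof of Theorem A

Let $T$ be a representation over a finite ring. The Galois action factors through a finite group $G$, and $T=T\otimes_{\mathbb Z_p[G]}T_G$. Define its ε-isomorphism as the base change of $E_G$. By the uniqueness in Proposition 7.3, this does not depend on $G$. For $\mathcal O_L$ and for group rings, pass to the limit, using Lemma 7.1(3).

Compatibility with base change holds by construction. An exact sequence of representations is an exact sequence of bimodules. It gives a natural isomorphism between the corresponding functors on determinant categories. Applying naturality to $E_G$ proves multiplicativity.

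For commutative rings, Proposition 7.3 shows that we recover the isomorphisms of §3. Proposition 3.4 and Theorem 6.1 then give the de Rham condition.

The conditions on change of $\zeta$, Frobenius and duality each assert that a certain element of $K_1(\breve\Lambda)$ is trivial. The formation of that element commutes with base change, so it suffices to treat $T_G$. By Lemma 7.1(1) we may test on Artin representations. These and their Tate duals are de Rham, and the conditions become the known identities for $\varepsilon^{\rm dR}$ ([FK, §3.3]; [N1, §3.3]). This also gives the remaining assertions of Theorem A.

Finally, any system as in Theorem B is determined on $T_G$ by Lemma 7.1(1), and hence everywhere by base change. ∎

### Proof of Corollary C

Let $N/K$ be a Galois extension of $p$-adic fields. Apply Theorem B to $\Lambda=\mathbb Z_p[\mathrm{Gal}(N/K)]$ and $T=\mathrm{Ind}_N^{\mathbb Q_p}\mathbb Z_p(1)$. It shows that the de Rham ε-isomorphisms of all the specializations of $T$ come from one trivialization over $\breve\Lambda$. This is the conjecture $C^{\rm na}_{EP}(N/K,\mathbb Q_p(1))$. Bley and Cobbe [BC2], following Izychev and Venjakob, proved that it is equivalent to Breuning's conjecture.

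The local conjecture at all finite places implies the global ε-constant conjecture [Br, Corollary 4.2]. The image of the global conjecture in the locally free class group is Chinburg's $\Omega(2)$-conjecture [BlB]. By [BrB, §5], the global conjecture also makes the leading term conjectures at $s=0$ and $s=1$ equivalent. ∎
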